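\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\lib}{\mathbb L}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\D}{\mathfrak D}
\newcommand{\M}{\mathcal M}
\newcommand{\Har}{\mathcal H}
\newcommand{\wmc}{\widetilde{\operatorname{MC}}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\aut}{aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
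\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Every conical quotient is a moduli space of rational homotopy types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, in any range of degrees, every finite dimensional differential graded Lie algebra with positive weights controls the rational homotopy types having some finite dimensional cohomology algebra. The automorphism group of that algebra can be prescribed as well. This determines which quotients are moduli spaces of rational homotopy types, and answers a question of Schlessinger and Stasheff.
\end{abstract}

\section*{Introduction}

A simply connected rational space is a deformation of the formal space with the same cohomology algebra $A$. When $A$ is finite dimensional these deformations form an affine cone, and the homotopy types are the orbits of a linear algebraic group acting on it \cite{hs,fe,ls,ss}. In the description of Y. F\'elix, M. Fuentes and A. Murillo \cite[\S5]{ffm}, which we follow, the cone is the Maurer-Cartan scheme of a differential graded Lie algebra (dgl) $\D_A$ of derivations of the Quillen model of the formal space. The group is generated by $\aut(A)$ and the gauge group of $\D_A$.

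This paper is about the converse. M. Schlessinger and J. Stasheff wrote that ``the principal problem left is to decide whether an arbitrary quotient variety can arise as a moduli space for homotopy types or fibrations'' \cite[\S1.3]{ss}. They expected the only restrictions to be that the variety is conical and, for fibrations, that the group is unipotent \cite[\S9.4]{ss}. The earlier results known to us realize particular quotients: spaces of forms modulo the general linear group \cite[\S9.4]{ss}, finite sets of any cardinality \cite{lu}, and the examples in \cite{fe,ffm,sy}.

We solve this problem by realizing the controlling dgl itself. The following is Theorem \ref{main}.

\begin{theorem*}
Let $G$ be a linear algebraic group over $\Q$ with a nontrivial central cocharacter $\lambda$. Let $\g$ be a finite dimensional dgl on which $G$ acts with positive $\lambda$-weights, and let $n\ge1$. There is a finite dimensional cohomology algebra $A$ such that $\aut(A)\cong G$ and $\D_A$ coincides in degrees $\le n$ with a sub dgl equivariantly quasi-isomorphic to $\g$.
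\end{theorem*}

A \emph{conical pair} $(H,Z)$ consists of the following data over $\Q$. First, a linear algebraic group $H=G\ltimes U$, with $U$ unipotent, and a nontrivial central cocharacter $\lambda$ of $G$ having positive weights on the Lie algebra of $U$. Second, an affine $H$-scheme $Z$ of finite type whose coordinate ring is graded by $\lambda$ in degrees $\ge0$, with only the constants in degree $0$. In \S\ref{moduli} we obtain:

\begin{theorem*}
The moduli spaces of simply connected rational homotopy types with a fixed nonzero finite dimensional reduced cohomology algebra are exactly the quotients $Z/H$ of conical pairs. Each conical pair can be realized in such a way that the stabilizer of a point is the group of self homotopy equivalences of the corresponding space.
\end{theorem*}

The statement holds in families, that is, over every commutative $\Q$-algebra. It has the following consequences.

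\begin{itemize}
\item Every projective scheme over $\Q$ is the fine moduli space of the non formal rational homotopy types with some cohomology algebra. In particular these moduli spaces satisfy Murphy's law, in the sense of \cite{va}, for singularities defined over $\Q$.
\item Every linear algebraic group over $\Q$ is the group of self homotopy equivalences of the rationalization of a simply connected finite complex.
\item Deciding whether a finite dimensional algebra is intrinsically formal is at least as hard as Hilbert's tenth problem over $\Q$. The preprint \cite{op} shows that the latter problem is undecidable.
\end{itemize}

The second item is the exact converse of the algebraicity theorem of D. Sullivan and C. Wilkerson \cite{su,wi}. Sullivan had observed that all arithmetic groups arise from finite complexes up to commensurability \cite[\S10]{su}. C. Costoya and A. Viruel realized all finite groups \cite{cv1} and a class of orthogonal groups \cite{cv2}.

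In \S\ref{manifolds} we show that the same quotients occur for closed manifolds, and we settle the part of the problem concerning fibrations:

\begin{theorem*}
For every conical pair $(G\ltimes U,Z)$ there are an integer $k$ and a simply connected rational space $F$ with finite dimensional cohomology such that
$$[\mathbb HP^k,B\aut_1(F)]\cong Z(\Q)/U(\Q).$$
\end{theorem*}

The construction has three steps. In \S\ref{koszul} we embed $\g$ in the homotopy Lie algebra of a formal space. In \S\ref{derivations} we build an algebra whose deformations are those of a map into that space. In \S\ref{automorphisms} we add classes which cut the automorphism group down to $G$ without creating deformations.

Several ideas have precedents. Encoding presentations by quadratic ones is a theme of D. Anick's work \cite{an}. Prescribing automorphism groups through stabilizers of tensors goes back to Chevalley and is used in \cite{su,gp}. Removing scalings by means of relations among powers of classes is the mechanism behind the rigid spaces of M. Arkowitz and G. Lupton \cite{al}.

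\section{Preliminaries}\label{prelim}

Vector spaces, schemes and algebraic groups are defined over $\Q$, and $W^\sharp$ is the dual of $W$. Algebras are commutative and associative, and have no unit unless they are given with one. We write $A_+=\Q\oplus A$. Groups act on algebras from the right and on their duals from the left. A \emph{cohomology algebra} is a finite dimensional graded commutative algebra concentrated in degrees $\ge2$.

The Quillen model of the formal space with reduced cohomology $A$ is $L_A=(\lib(V),d)$, where $V=s^{-1}A^\sharp$ and $d$ is dual to the product. We fix a homogeneous basis of $A$. The elements $e^\sharp$ of the dual basis are the \emph{letters}, and an iterated bracket of $k$ letters is a \emph{word of length $k$}. The letter $e^\sharp$ inherits from $e$ its degree $\deg$ in $A$, as well as any other grading that $A$ may have. These gradings are extended additively to words.

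The dgl $\Der L_A$ is spanned by the \emph{elementary derivations} $v\mapsto x$, which send a letter $v$ to a word $x$ and the other letters to zero. If $x$ has length $k$, the \emph{weight} $w$ and the homological degree $j$ of this derivation are
\begin{equation}\label{weight}
w=\deg x-\deg v,\qquad j=w-k+1.
\end{equation}
We denote by $\D_A\subset\Der L_A$ the sub dgl of positive weight. It contains all the derivations of positive degree. In degrees $0$ and $-1$ it is spanned by those with $k\ge2$ and $k\ge3$ respectively. So in degrees $\ge-1$ it is the dgl of \cite[\S5]{ffm}.

\begin{definition}\label{groupoid}
Let $\g$ be a dgl, finite dimensional in each degree, with an additional grading by positive weights. Let an algebraic group $G$ act on $\g$ preserving weights. For a unital commutative $\Q$-algebra $R$, the groupoid $\M(G,\g)(R)$ has $\MC(\g\otimes R)$ as its set of objects. A morphism $z\to z'$ is an element of $G(R)\ltimes\exp(\g_0\otimes R)$ taking $z$ to $z'$, modulo $\exp\bigl(d_z(\g_1\otimes R)\bigr)$. Here $d_z=d+\ad_z$, and $\exp(\g_0\otimes R)$ acts by gauge transformations. We set
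$$\M_A=\M(\aut(A),\D_A).$$
\end{definition}

The groupoid $\M(G,\g)$ only involves the part of $\g$ in degrees $\le1$. We write $\wmc(\g)$ for the set of gauge classes in $\MC(\g)$.

An object of $\M_A(\Q)$ is a minimal Quillen model whose quadratic part is $d$, and a morphism is a homotopy class of isomorphisms. Hence $\M_A(\Q)$ is equivalent to the groupoid of simply connected rational spaces with reduced cohomology isomorphic to $A$ and homotopy classes of homotopy equivalences; see \cite{qu1,ta} and \cite[\S5]{ffm}. The object $0$ is the formal space.

\begin{proposition}\label{invariance}
An equivariant, weight preserving quasi-isomorphism $\g\to\g'$ induces equivalences $\M(G,\g)(R)\to\M(G,\g')(R)$.
\end{proposition}

\begin{proof}
A morphism of completely filtered dgl's which is a quasi-isomorphism on every term of the filtration induces a weak equivalence of Maurer-Cartan simplicial sets \cite[Theorem 1.1]{dr}. We apply this to the weight filtrations of $\g\otimes R$ and $\g'\otimes R$. The components of the simplicial set are the gauge classes, and its fundamental group at $z$ is $\exp H_0(\g\otimes R,d_z)$ \cite[Theorem 1.1]{be}. This proves the statement when $G$ is trivial. In general, a morphism $z\to z'$ is an element $g\in G(R)$ together with a morphism $gz\to z'$ for the trivial group.
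\end{proof}

The algebras that we construct are evenly graded, so all the letters are odd and
$$dv=-\tfrac12\sum_{e,e'}v(ee')\,[e^\sharp,e'^\sharp].$$
As a differential Lie superalgebra, $L_A$ then depends only on the underlying ungraded algebra. This allows us to work with $L_A$ before choosing the degrees.

For such an algebra $A$ and an $A$-module $M$, the \emph{Harrison complex} is
$$\Har(A,M)=M\otimes L_A,\qquad y\otimes x\longmapsto y\otimes dx+\sum_e ey\otimes[e^\sharp,x].$$
Up to signs, $\Har(A,A)$ is the complex $\Der L_A$, where $y\otimes x$ is the derivation $v\mapsto v(y)x$. In characteristic zero $\Har(A,M)$ computes the Andr\'e-Quillen cohomology of $A_+$ with coefficients in $M$ \cite{qu2}. That is, up to a shift, its cohomology is that of $\Der(P,M)$ for any free dg algebra resolution $P\to A_+$. This identification respects additional gradings on $A$ and $M$.

\section{A Koszul envelope of a Lie algebra with positive weights}\label{koszul}

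From here to the end of \S\ref{automorphisms} we fix $G$, $\lambda$, $\g$ and $n$ as in the first theorem of the Introduction. We begin with some normalizations.

As $\lambda$ is central, its weight spaces in a faithful representation are $G$-stable. Taking the determinant of one of them, or its inverse, we get a character of $G$ which is positive on $\lambda$. Twisting a faithful representation by a large power of this character, and adding the character itself, we get a faithful representation $F$ with positive weights. After adding to $\g$ the acyclic abelian dgl $F\oplus sF$, we may assume that $G$ acts faithfully on $\g$.

Next we replace $\lambda$ by a large even power. Then every homogeneous element of $\g$, of weight $w$ and degree $j$, has $w$ even and
$$\ell:=w-j\ge1.$$
Finally, we fix a character $\chi$ with $\chi(\lambda(t))=t^c$, where $c$ is even and $c\ge n+2$.

Let $\widetilde\g=\Q\delta\oplus\g$ be the graded Lie algebra in which $\delta$ has degree $-1$, is fixed by $G$, and satisfies $[\delta,\delta]=0$ and $[\delta,x]=dx$. It is bigraded by $(w,\ell)$, with $\delta$ in bidegree $(0,1)$, and the parity of an element is that of $\ell$. Choose $m\ge2$ such that $\widetilde\g_{w,\ell}=0$ whenever $w>m$ or $\ell>m$.

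Let $\Lambda$ be the exterior algebra on $m^2+1$ odd variables $\zeta_i$. Let $\mathfrak d$ be the odd abelian Lie algebra spanned by the derivations $\partial/\partial\zeta_i$. Define
$$\pi=\mathfrak d\ltimes\mathfrak k,\qquad \mathfrak k=\bigoplus_{w,\ell}\widetilde\g_{w,\ell}\otimes\Lambda^{<\ell}\ \subset\ \widetilde\g\otimes\Lambda.$$
This is a finite dimensional Lie superalgebra with an action of $G$. We grade it by $\Z^3$, placing $\widetilde\g_{w,\ell}\otimes\Lambda^e$ in degree $(w,\ell,\ell-e)$ and $\mathfrak d$ in degree $(0,0,1)$. The third coordinate is the \emph{level}. It is positive, it determines the parity, and
\begin{equation}\label{diagonal}
\pi_{(w,\ell,\ell)}=\widetilde\g_{w,\ell}.
\end{equation}

\begin{proposition}\label{linear}
In each level $p\le m$, the Chevalley-Eilenberg homology $H_i(\pi)$ vanishes unless $i=p$.
\end{proposition}

\begin{proof}
Filter the Chevalley-Eilenberg complex $\Sym(s\mathfrak d)\otimes\Sym(s\mathfrak k)$ by the number $k$ of factors from $\mathfrak k$. In level at most $m$ we have $k\le m$. The first page is a direct summand of a sum of groups $H_*(\mathfrak d,Y)$ with
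$$Y=\Lambda^{<\ell_1}\otimes\dots\otimes\Lambda^{<\ell_k},\qquad \ell_t\le m.$$
For a $\mathfrak d$-module $Y$ graded by the degree in the $\zeta_i$, write $H_i(Y)_e$ for the homology at $\Sym^i(s\mathfrak d)\otimes Y_e$. A class in this group has homological degree $i+k$ and level $i+\sum_t\ell_t-e$. Clearly $e+k\le\sum_t\ell_t\le m^2$. We must show that $H_i(Y)_e\ne0$ forces $e+k=\sum_t\ell_t$.

Let $Y^t$ be obtained from $Y=Y^0$ by replacing each of the first $t$ factors $\Lambda^{<\ell}$ with $\Lambda/\Lambda^{<\ell}$. There are exact sequences
$$0\to Y^{t-1}\to F^t\to Y^t\to0$$
in which $F^t$ has $\Lambda$ as a tensor factor. Now $\Lambda$ is free over $U\mathfrak d$ on its top element. Hence $F^t$ is free on elements of degree $>m^2$, and $H_*(F^t)_{e'}=0$ for $e'\le m^2$. The connecting maps are therefore surjections
$$H_{i+k}(Y^k)_{e+k}\twoheadrightarrow\dots\twoheadrightarrow H_{i+1}(Y^1)_{e+1}\twoheadrightarrow H_i(Y)_e.$$
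Since $Y^k$ vanishes in degrees less than $\sum_t\ell_t$, the result follows.
\end{proof}

Let $\pi^{(p)}$ be the part of $\pi$ of level $p$. Let $T$ be the non unital polynomial algebra on $(\pi^{(1)})^\sharp$, divided by the quadrics dual to the bracket $\pi^{(1)}\otimes\pi^{(1)}\to\pi^{(2)}$ and by all products of more than $m$ factors. It is $\Z^3$-graded and $G$ acts on it.

\begin{corollary}\label{model}
Consider the map $\psi\colon L_T\to\pi$ which is the identity on the letters of level one and zero on the other letters. It is an equivariant morphism of differential Lie superalgebras, and a quasi-isomorphism in levels $\le m$.
\end{corollary}

\begin{proof}
The coalgebra $T^\sharp$ consists of the cycles in $\bigoplus_{1\le p\le m}\Sym^p(s\pi^{(1)})$. It is a subcoalgebra of the reduced Chevalley-Eilenberg complex $\mathscr C(\pi)$. By Proposition \ref{linear} its inclusion is a quasi-isomorphism in levels $\le m$. Quillen's functor $\mathscr L$ preserves this property, since word length is bounded in each level. The map $\psi$ is the composite of $L_T\to\mathscr L\mathscr C(\pi)$ with the canonical quasi-isomorphism $\mathscr L\mathscr C(\pi)\to\pi$ of \cite[Appendix B]{qu1}.
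\end{proof}

\section{Algebras with a prescribed Lie algebra of derivations}\label{derivations}

Let $B=\Q[b,\beta]/(b^{m+1},\beta^{m+1})$. Since $[\delta,\delta]=0$, there is an algebra morphism $f\colon T\to B$ given on generators by $f(e)=e(\delta)\beta$. For an integer $r\ge1$, to be chosen below, put
$$C=uB[u]/(u^{r+1}),\qquad A_1=T\oplus C,$$
where $T$ multiplies $C$ through $f$.

We give $A_1$ a \emph{multidegree} in $\Z^4$. On $T$ it is the previous $\Z^3$-degree followed by $0$. The elements $b$, $\beta$ and $u$ have multidegrees $(1,0,0,0)$, $(0,1,1,0)$ and $(0,0,0,1)$. The multidegree of every letter is nonzero and has nonnegative coordinates.

Let $G$ act on $T$ as before and trivially on $B[u]$. We twist this action by $\chi^{-w}$, where $w$ is the first coordinate of the multidegree. The $\lambda$-weight for the twisted action is called the \emph{offset}. Thus
\begin{equation}\label{offset}
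\text{the offset is $(1-c)w$ on $T$, and $-cw$ on $B[u]$.}
\end{equation}
All offsets are even and $\le0$.

The algebra $A_1$ is generated by the span $N_1$ of the level one part of $T$ and the elements $ub^w$. No decomposable element has the multidegree of one of these generators.

\begin{lemma}\label{generators}
Let $v$ be a letter of $T$ or one of the letters $(ub^w)^\sharp$. A word of $L_{A_1}$ with the multidegree of $v$ has the offset of $v$.
\end{lemma}

\begin{proof}
In the first case the last coordinate is $0$, so the word only contains letters of $T$ and (\ref{offset}) applies. In the second case the level is $0$ and the last coordinate is $1$, so the word is a multiple of $v$.
\end{proof}

\begin{definition}
We denote by $\D'\subset\Der L_{A_1}$ the span of the elementary derivations $v\mapsto x$ such that $x$ has the multidegree of $v$ and a strictly larger offset. The weight of such a derivation is the difference $w$ of the offsets, and its degree is $w-k+1$, where $k$ is the length of $x$.
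\end{definition}

This is a finite dimensional dgl with an action of $G$. By Lemma \ref{generators} its elements vanish on $T^\sharp$ and on $N_1^\sharp$.

\begin{proposition}\label{comparison}
For $r$ large enough, there are a finite dimensional dgl $\h$ and equivariant quasi-isomorphisms $\g\longleftarrow\h\longrightarrow\D'$.
\end{proposition}

\begin{proof}
In a Harrison complex, we use the superscript $+$ for the span of the elements $y\otimes x$ in which $x$ has the multidegree of $y$ and a strictly larger offset.

The element $\phi=\sum_e f(e)\otimes e^\sharp$ is Maurer-Cartan in $B\otimes L_T$, and $\Har(T,B)$ is this Lie algebra with differential $d+\ad_\phi$. Define
$$\h=\Har(T,B)^+=\bigoplus_{1\le w\le m}\ \bigoplus_{1\le\ell\le m} b^w\beta^\ell\otimes(L_T)_{(w,\ell,\ell)}.$$
If $x$ has length $k$, the element $b^w\beta^\ell\otimes x$ has weight $w$ by (\ref{offset}), and we give it degree $w-k$. The twist by $\chi^{-w}$ does not affect the action of $G$ on $\h$ or on $\D'$.

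\smallskip
\emph{The first map.} By (\ref{diagonal}) we may define $\h\to\g$ by $b^w\beta^\ell\otimes x\mapsto\psi(x)$. It is a dgl morphism because $(1\otimes\psi)(\phi)=\beta\otimes\delta$. Filtering both sides by $\ell$, Corollary \ref{model} shows that it is a quasi-isomorphism.

\smallskip
\emph{The second map.} The algebra $B$ acts on $C^\sharp$ by transposition. For $y\in B$ and $x\in L_T$, let $\theta(y\otimes x)$ be the derivation of $L_{A_1}$ which vanishes on $T^\sharp$ and is given on $C^\sharp$ by
$$\theta(y\otimes x)(v)=-[x,yv].$$
By the Jacobi identity, $\theta$ is a morphism of Lie algebras.

The differential of $L_{A_1}$ is $d_T+d_C+\theta(\phi)$, where $d_T$ and $d_C$ are the differentials of $L_T$ and $L_C$, extended by zero. Clearly $[d_T,\theta(y\otimes x)]=\theta(y\otimes dx)$. The product of $C$ is $B$-bilinear, so its dual $\Delta v=\sum v'\otimes v''$ satisfies
$$\Delta(yv)=\sum yv'\otimes v''=\sum v'\otimes yv''.$$
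Hence $\theta(y\otimes x)(d_Cv)=-[x,d_C(yv)]$, which says that $[d_C,\theta(y\otimes x)]=0$. Thus $\theta$ restricts to an equivariant dgl morphism $\h\to\D'$.

Put $M_r=B[u]/(u^{r+1})$. The exact sequence of $A_1$-modules $0\to C\to M_r\to B\to0$ gives an exact sequence
$$0\to\Har(A_1,C)^+\to\Har(A_1,M_r)^+\to\Har(A_1,B)^+\to0.$$
The first term is $\D'$, since the elements of $\D'$ vanish on $T^\sharp$. The last term is $\h$, by inspection of the last coordinate of the multidegree. If $y\otimes x\in\h$ is viewed in the middle term, its differential acquires the extra summand $\sum_e ey\otimes[e^\sharp,x]$, where $e$ runs over the basis of $C$. This is $\pm\theta(y\otimes x)$. So the middle term is the mapping cone of $\theta$, up to signs, and it remains to show that it is acyclic.

\smallskip
\emph{Acyclicity.} Consider the unital algebra $\mathcal A=\Q\oplus T\oplus uB[u]$, without truncation in $u$. A cochain which preserves the multidegree and has values in $M_r$ only involves letters whose last coordinate is at most $r$. Therefore $\Har(A_1,M_r)^+$ computes the part of the Andr\'e-Quillen cohomology of $\mathcal A$ with coefficients in $M_r$ which has multidegree zero and positive weight.

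Grade $\mathcal A$ by the sum $i$ of the first and third coordinates. Its part with $i=0$ is $\Q[u]$, and its part for each $i$ is a finitely generated $\Q[u]$-module. We claim that $\mathcal A$ has a free resolution
$$P=\Q[u]\otimes\Sym(W_1\oplus W_2\oplus\cdots),$$
graded by multidegree and offset, in which each $W_i$ is finite dimensional and has nonnegative last coordinates.

Indeed, suppose that $W_1,\dots,W_{i-1}$ have been chosen so as to give a quasi-isomorphism below grade $i$. In grade $i$, the cone of the resulting map to $\mathcal A$ is a bounded complex of finitely generated, nonnegatively graded $\Q[u]$-modules. It has a finite graded free resolution, and we take its generators as a basis of $W_i$.

For an $\mathcal A$-module $M$ we have $\Der(P,M)=\Hom(\Q u\oplus\bigoplus_iW_i,M)$. If $M$ is one of $M_r$, $B[u]$ or $B[u^{\pm1}]$, the derivations of multidegree zero only involve $u$ and $W_1,\dots,W_{2m}$. Choose $r$ at least as large as the last coordinates of all these generators. Then the maps
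$$\Der(P,M_r)\longleftarrow\Der(P,B[u])\longrightarrow\Der(P,B[u^{\pm1}])$$
are isomorphisms in multidegree zero.

The kernel and cokernel of $\mathcal A\to B[u]$ are killed by $u$, so $\mathcal A[u^{-1}]=B[u^{\pm1}]$. As Andr\'e-Quillen cohomology is compatible with localization, the last complex computes the cohomology of $B[u^{\pm1}]$ with coefficients in itself. On $B[u^{\pm1}]$ the offset is the linear function $-cw$ of the multidegree, and the same holds on its Koszul resolution. Hence the cohomology in multidegree zero is concentrated in weight zero, and its part of positive weight vanishes.
\end{proof}

We fix such an $r$ from now on.

\section{Algebras with a prescribed group of automorphisms}\label{automorphisms}

We enlarge $A_1$ twice. The first enlargement reduces the automorphisms to $G$ and some scalings. The second one fixes the degrees and removes these scalings. In both cases, products not explicitly mentioned are zero. The group of multidegrees is enlarged to a lattice $\Gamma\supset\Z^4$ by adding the basis vectors $\alpha,\eta,\sigma,\xi_\nu$ which appear below.

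Take two classes $a$ and $a'$ of multidegree $\alpha$, on which $G$ acts trivially and by $\chi^{-1}$ respectively. Their offsets are $0$ and $-c$. Put $N=N_1\oplus\Q a\oplus\Q a'$, and let $N=\bigoplus_iN_{[i]}$ be its decomposition by multidegree and offset. The group $G$ preserves each $N_{[i]}$. It acts faithfully on $E=N^\sharp$, because it acts faithfully on $\g$ and $a'$ detects the twist.

Choose a basis $\{e_j\}$ of $E$. For $y\in N$, let $y^{(j)}$ be the linear function $g\mapsto y(ge_j)$ on $\End(E)$. Thus $\End(E)^\sharp=\bigoplus_jN^{(j)}$ is a sum of copies of $N$, and $G$ acts on it by left translation.

Let $G\cdot\Gm\subset GL(E)$ be the product of $G$ with the scalars. The ideal $I$ of polynomials on $\End(E)$ which vanish on it is homogeneous. Choose $k\ge2$ such that $I$ is generated in degrees $\le k$, and let
$$S=\Bigl(\bigoplus_{1\le p\le k}\Sym^p\End(E)^\sharp\Bigr)\Big/I_k,$$
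where products of degree $>k$ are zero. An element of $S$ of polynomial degree $p$ and offset $\epsilon\le0$ is given the multidegree $p\eta-\epsilon\sigma$.

For each pair $\nu=(i,j)$ take two classes $t_\nu$ and $t'_\nu$ fixed by $G$, which we call \emph{tags}, and a copy $\overline N_\nu$ of $N_{[i]}$. Writing $\bar y\in\overline N_\nu$ for the copy of $y\in N_{[i]}$, we set
$$t_\nu\,y=t'_\nu\,y^{(j)}=\bar y.$$
The tag $t_\nu$ has multidegree $\xi_\nu$. The multidegrees of $\overline N_\nu$ and $t'_\nu$ are those that make these products homogeneous. We obtain an algebra
$$A_2=A_1\oplus\Q a\oplus\Q a'\oplus S\oplus\bigoplus_\nu\bigl(\Q t_\nu\oplus\Q t'_\nu\oplus\overline N_\nu\bigr)$$
with an action of $G$, whose offsets are even and $\le0$. It is associative because the tags annihilate the decomposable elements and the $\overline N_\nu$ annihilate everything.

\begin{lemma}\label{second}
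\emph{(i)} Let $v$ be a letter of $A_2$, and let $x$ be a word with the multidegree of $v$ and a larger offset. Then either $v\mapsto x$ belongs to $\D'$, or $x$ has length at most $2$ and the offsets differ by $c$.

\emph{(ii)} An automorphism of $A_2\otimes\overline\Q$ which preserves multidegrees and offsets, and fixes $a$ and the tags, is given by an element of $G(\overline\Q)$.
\end{lemma}

\begin{proof}
(i) The $\xi_\nu$-coordinates of all the letters are nonnegative. The letters on which they all vanish have all their coordinates nonnegative.

Hence, if $v$ is a letter of $A_1$, of $S$, or one of $a^\sharp,a'^\sharp$, then the letters of $x$ are of the same kind. In the first case $v\mapsto x$ is in $\D'$. The second case is impossible, since on $S$ the multidegree determines the offset linearly. In the third case $x$ is a single letter.

If $v$ is dual to a tag its offset is $0$, and no word has a larger one.

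Finally, let $v$ be a letter of $\overline N_\nu$, with $\nu=(i,j)$. Then $x$ contains exactly one letter with $\xi_\nu$-coordinate $1$, and the other letters have no $\xi$-coordinates. If this letter belongs to $\overline N_\nu$, it is all of $x$. If it is $t_\nu'^\sharp$, the rest of $x$ is a letter of $S$ with the offset of $N_{[i]}$. Neither case raises the offset. If it is $t_\nu^\sharp$, the rest of $x$ has the multidegree of $N_{[i]}$. By Lemma \ref{generators} the offset can then increase only if $N_{[i]}=\Q a'$ and $x$ is a multiple of $[t_\nu^\sharp,a^\sharp]$.

(ii) Such an automorphism $\varphi$ preserves $S$, $\End(E)^\sharp$ and each $N_{[i]}$. It acts on $N$ by some $g\in GL(E)$. For $Y=\sum_jy_j^{(j)}\in\End(E)^\sharp$ and $\nu=(i,j)$, we have $t'_\nu Y=t_\nu y_j$. Applying $\varphi$ to these identities gives $\varphi(Y)=\sum_j\varphi(y_j)^{(j)}$. So $\varphi$ acts on $\End(E)^\sharp$ as left translation by $g$, and this translation preserves $I_k$.

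Evaluating at the identity, we see that $I_k$ vanishes at $g$. Thus $g\in G\cdot\Gm$, and in fact $g\in G$ because $a$ is fixed. As $A_2$ is generated by $N$, $\End(E)^\sharp$ and the tags, $\varphi$ is the action of $g$.
\end{proof}

We now choose a \emph{height} $h\colon\Gamma\to\Z$. This is a linear form, positive on the letters of $A_2$, such that
\begin{equation}\label{height}
\text{a word with the height of a letter has the multidegree of that letter.}
\end{equation}
To find it, start with a real linear form which is injective on $\Gamma$ and positive on the letters. One exists: take positive values on the basis, generic and large on the $\xi_\nu$. Only finitely many multidegrees of words have a value at most twice the largest value of a letter. Any close enough rational form separates these, and remains larger on the other words than on any letter. Then clear denominators.

Let $\mu-2$ be the largest height of a letter, and put $K=16\mu+14$. All the choices so far are independent of the last parameter, a large integer $J$. Set
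$$\tau=2^Jc,\qquad q=8\tau,\qquad\rho=\mu q+3\tau,$$
so that $K\tau=2\rho+q$. An element of $A_2$ of height $h$ and offset $\epsilon$ is placed in degree $qh+\epsilon$. We define $A$ by adding to $A_2$ the following basis elements:
$$
\begin{array}{lll}
x_*&\text{of degree }\rho,&\\
x_j&\text{of degree }\rho-2^jc,&0\le j\le J,\\
z_*&\text{of degree }\rho+qh(a)-c,&\\
z_j&\text{of degree }2\rho-2^{j+1}c,&0\le j<J,\\
y_i&\text{of degree }i\tau,&K\le i\le4K-2.
\end{array}
$$
The new products are
\begin{align}
&x_0\,a=x_*\,a'=z_*,\qquad x_j^2=x_*\,x_{j+1}=z_j\quad(0\le j<J),\label{chain}\\
&y_iy_{i'}=y_{i+i'}\quad(K\le i,i'<2K),\qquad y_Ky_{2K}=y_{3K},\label{powers}\\
&v\,y_{2K-1}=y_{2K-1+\deg v/\tau}\quad\text{for $v$ a tag or one of $a$, $x_*$, $x_J$.}\label{ties}
\end{align}
In (\ref{ties}) the number $\deg v/\tau$ is an integer between $8$ and $K$. The only nonzero triple product involving (\ref{chain})--(\ref{ties}) is $y_K^3$, so $A$ is associative. It is evenly graded, and for large $J$ its degrees lie between $4\tau$ and $4K\tau$.

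Let $g\in G$ act on $A_2$ by its previous action multiplied by $\chi(g)^{qh/c}$. Let it act on a new basis element of degree $D$ by $\chi(g)^{D/c}$. The last formula also holds on $a$, $a'$ and the tags, so this is an action by automorphisms of $A$. The element $\lambda(t)$ acts in degree $D$ by $t^D$.

\begin{proposition}\label{group}
For large $J$, the morphism $G\to\aut(A)$ is an isomorphism.
\end{proposition}

\begin{proof}
In characteristic zero it is enough to prove bijectivity on $\overline\Q$-points. If $g$ acts trivially, comparing $a$ with $a'$ gives $\chi(g)=1$. Then $g=1$ because $G$ acts faithfully on $N$.

Let $\varphi$ be an automorphism. For large $J$ the degree of an element of $A_2$ determines its height and its offset, and by (\ref{height}) its multidegree. The new basis elements have distinct degrees, larger than those of $A_2$. Hence $\varphi$ preserves $A_2$ with its gradings. It multiplies each new basis element, each tag, and each of $a$ and $a'$ by a scalar, which we denote by $s(\cdot)$.

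By the first relations in (\ref{powers}), $s(y_i)=s_0s^i$ for $K\le i<2K$ and some scalars $s_0,s$. The relation $y_K^3=y_{3K/2}^2$ gives $s_0=1$, and then $s(y_i)=s^i$ for all $i$. By (\ref{ties}), $s(v)=s^{\deg v/\tau}$ when $v$ is a tag or one of $a$, $x_*$, $x_J$.

In particular $\varphi$ acts on $a$ and on the tags by $s^{8h}$. By Lemma \ref{second}(ii), it acts on $A_2$ as $s^{8h}$ times the previous action of some $g\in G$. Thus $s(a')/s(a)=\chi(g)^{-1}$, and (\ref{chain}) gives
$$s(x_j)/s(x_*)=\chi(g)^{-2^j},\qquad0\le j\le J.$$
For $j=J$ the left side is $s^{-1}$. Hence $s=\chi(g)^{\tau/c}$, and $\varphi$ is the action of $g$.
\end{proof}

It remains to see that no deformations have been created. Below, \emph{bounded} and $O(1)$ mean bounded independently of $J$.

\begin{lemma}\label{digits}
Fix $K'$. For large $J$, no sum of at most $K'$ degrees of letters of $A$ is congruent modulo $\tau$ to an integer $w$ with $1\le w\le K'$.
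\end{lemma}

\begin{proof}
Modulo $\tau$, the degree of a letter is either a bounded nonpositive integer or a number $-2^jc$. So such a congruence would give
$$w'+c\sum_t2^{j_t}\equiv0\pmod{2^Jc},$$
with $w'\ge1$ bounded and a bounded number of summands. Then $c$ divides $w'$, and the last $J$ binary digits of $(w'/c-1)+\sum_t2^{j_t}$ are all equal to $1$. But this number is a sum of a bounded number of powers of $2$, so it has a bounded number of nonzero binary digits.
\end{proof}

The algebra $A_1$ is a quotient of $A$, so $L_{A_1}$ is a sub dgl of $L_A$. The differential of a letter outside $A_1$ only involves letters outside $A_1$ and letters of $N_1$. As the elements of $\D'$ vanish on $N_1^\sharp$, extension by zero makes $\D'$ a sub dgl of $\D_A$. This inclusion is equivariant, and it preserves weights and degrees by (\ref{weight}).

\begin{proposition}\label{range}
For large $J$, every element of $\D_A$ of degree $\le n$ belongs to $\D'$.
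\end{proposition}

\begin{proof}
Let $v\mapsto x$ be an elementary derivation of degree $\le n$, weight $w\ge1$ and length $k$. By (\ref{weight}), $w\le n+k-1$. The degrees of the letters lie between $4\tau$ and $4K\tau$, so $4\tau k\le4K\tau+n+k-1$. For large $J$ this gives $k\le K$. Thus $k$ and $w$ are bounded. Note also that
\begin{equation}\label{excluded}
\text{it is impossible that $k\le2$ and $c$ divides $w$,}
\end{equation}
since the degree would then be at least $c-1>n$. There are three cases.

\smallskip
\emph{The letter $v$ belongs to $A_2$.} The new letters have degree larger than $\deg v+2q$, so $x$ only contains letters of $A_2$. Then $w=q\bigl(h(x)-h(v)\bigr)+O(1)$, which forces $h(x)=h(v)$. By (\ref{height}) the multidegrees agree, and $w$ is the difference of the offsets. By Lemma \ref{second}(i) and (\ref{excluded}), the derivation is in $\D'$.

\smallskip
\emph{The letter $v$ is dual to some $y_i$.} Then $\deg x\equiv w\pmod\tau$, contrary to Lemma \ref{digits}.

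\smallskip
\emph{The letter $v$ is dual to one of $x_*,x_j,z_*,z_j$.} The $y_i$ have degree at least $\deg v+q$, so they do not occur in $x$. Let the \emph{count} of $x_*,x_j,z_*$ be $1$, that of $z_j$ be $2$, and that of the letters of $A_2$ be $0$. Give $z_*$ the height $h(a)$, and $x_*,x_j,z_j$ the height $0$. If $x$ has total count $\kappa$ and $v$ has count $\kappa_0\in\{1,2\}$, then
$$\deg x=\kappa\rho+qh(x)-\vartheta+O(1),\qquad\deg v=\kappa_0\rho+qh(v)-\vartheta_0+O(1),$$
where $0\le\vartheta\le\kappa\tau$ and $0\le\vartheta_0\le\tau$.

If $\kappa>\kappa_0$, then $w\ge q$ for large $J$, because $\rho\ge q(h(v)+2)+3\tau$. If $\kappa<\kappa_0$, then $-w$ is congruent modulo $q=8\tau$ to $3(\kappa_0-\kappa)\tau+\vartheta-\vartheta_0+O(1)$, which lies between $2\tau$ and $7\tau$ up to a bounded error. Both are impossible, since $w$ is bounded.

Hence $\kappa=\kappa_0$. As $|\vartheta-\vartheta_0|\le2\tau$, it follows that $h(x)=h(v)$. If $v\ne z_*^\sharp$, this height is $0$, and $x$ consists of at most two letters among those dual to $x_*,x_j,z_j$. If $v=z_*^\sharp$, then either $x$ is a multiple of $v$, or it consists of one letter dual to $x_*$ or $x_j$ and letters of $A_2$ of total height $h(a)$. By (\ref{height}) the latter reduce to one of $a^\sharp,a'^\sharp$. In all these cases $k\le2$ and $c$ divides $w$, contrary to (\ref{excluded}).
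\end{proof}

Propositions \ref{comparison}, \ref{group} and \ref{range} prove:

\begin{theorem}\label{main}
Let $G$ be a linear algebraic group with a nontrivial central cocharacter $\lambda$. Let $\g$ be a finite dimensional dgl with an algebraic action of $G$ whose $\lambda$-weights are positive, and let $n\ge1$. There is an evenly graded cohomology algebra $A$, concentrated in degrees $>n$, with the following properties.

\emph{(i)} There is an isomorphism of algebraic groups $\aut(A)\cong G$, under which the grading of $A$ is given by a positive power of $\lambda$.

\emph{(ii)} There is a finite dimensional $G$-stable sub dgl $\D'\subset\D_A$ which contains all the elements of degree $\le n$, and there are equivariant quasi-isomorphisms $\g\leftarrow\h\to\D'$ with $\h$ finite dimensional. \qed
\end{theorem}

\section{Moduli spaces of rational homotopy types with prescribed cohomology}\label{moduli}

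We write $Z\git H$ for the functor which assigns to $R$ the action groupoid of $H(R)$ on $Z(R)$. Two such groupoid valued functors are \emph{equivalent}, written $\simeq$, if they are joined by natural transformations which are equivalences for every $R$. Equivalent functors have the same associated stack.

\begin{proposition}\label{cone}
Let $(G\ltimes U,Z)$ be a conical pair. There is a finite dimensional dgl $\g=\g_0\oplus\g_{-1}\oplus\g_{-2}$, with an action of $G$ of positive weights, such that $\exp(\g_0)=U$ and $\MC(\g)\cong Z$ as $G\ltimes U$-schemes.
\end{proposition}

\begin{proof}
Choose a finite dimensional $G\ltimes U$-submodule $F_1\subset\mathcal O(Z)$ which contains $1$ and generates $\mathcal O(Z)$. Suppose that the relations among these generators are generated in degrees $\le k$. Let $F$ be the span of the products of $k$ elements of $F_1$. Let $Q$ be the kernel of the multiplication $\Sym^2F\to\mathcal O(Z)$.

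A linear map $\omega\colon F\to R$ with $\omega(1)=1$ extends to an algebra morphism $\mathcal O(Z)\to R$ if and only if all the quadrics in $Q$ vanish at $\omega$. Indeed, these equations imply $\omega(yy')=\omega(y)\omega(y')$ whenever $y$, $y'$ and $yy'$ lie in $F$. So $\omega$ is determined multiplicatively by its values on $F_1$, and these values satisfy the relations.

Let $\mathfrak u$ be the Lie algebra of $U$. Form the graded Lie algebra $\mathfrak u\oplus F^\sharp\oplus Q^\sharp$ in degrees $0,-1,-2$. Here $\mathfrak u$ acts naturally on the other two summands, and the bracket on $F^\sharp$ is dual to the inclusion $Q\subset\Sym^2F$. The only part of weight zero is the line spanned by the evaluation $\delta\in F^\sharp$ at the vertex of $Z$, and $[\delta,\delta]=0$.

Let $\g$ be the part of positive weight, with differential $\ad_\delta$. An element $z$ is Maurer-Cartan if and only if $[\delta+z,\delta+z]=0$, that is, if and only if $\delta+z$ is a point of $Z$. The gauge action of $x\in\mathfrak u$ is $\delta+z\mapsto e^{\ad_x}(\delta+z)$, which is the given action of $U$.
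\end{proof}

\begin{theorem}\label{quotients}
\emph{(i)} For every conical pair $(H,Z)$, with $H=G\ltimes U$, there is an evenly graded cohomology algebra $A$, as highly connected as desired, such that
$$\aut(A)\cong G,\qquad\wmc(\D_A)\cong Z(\Q)/U(\Q),\qquad\M_A\simeq Z\git H.$$
The formal space corresponds to the vertex of $Z$.

\emph{(ii)} Conversely, for every nonzero cohomology algebra $A$ there is a conical pair $(H,Z)$ such that the set of isomorphism classes of $\M_A(R)$ is $Z(R)/H(R)$, naturally in $R$.
\end{theorem}

\begin{proof}
(i) Apply Theorem \ref{main} to the dgl $\g$ of Proposition \ref{cone}. As $\D'$ and $\D_A$ coincide in degrees $\le1$, Proposition \ref{invariance} gives
$$\M_A=\M(G,\D')\simeq\M(G,\g).$$
The last functor is $Z\git H$, because $\g_1=0$. The same argument with the trivial group in place of $G$ identifies $\wmc(\D_A)$.

(ii) This is the classical direction. Take $Z=\MC(\D_A)$, $G=\aut(A)$ and $U=\exp\bigl((\D_A)_0\bigr)$, with the cocharacter given by the grading of $A$.
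\end{proof}

\begin{corollary}\label{projective}
Let $G_0$ be a linear algebraic group, $W$ a finite dimensional representation of $G_0$, and $Y\subset\mathbb P(W)$ a $G_0$-stable closed subscheme. There is a cohomology algebra $A$ such that the complement of the formal point in the stack associated to $\M_A$ is $[Y/G_0]$.

The non formal rational homotopy types with cohomology $A$ correspond to the orbits of $G_0(\Q)$ on $Y(\Q)$. Their groups of homotopy classes of self equivalences are the stabilizers.
\end{corollary}

\begin{proof}
Apply Theorem \ref{quotients} to the affine cone $Z$ over $Y$, with $U=1$ and $G=G_0\times\Gm$. The complement of the vertex in $Z$ is a $\Gm$-torsor over $Y$, and every rational point of $Y$ lifts to it.
\end{proof}

For $G_0=1$, the scheme $Y$ is a fine moduli space, and the spaces that it classifies have no nontrivial self equivalences. In particular, the complete local ring of any rational point on any scheme of finite type over $\Q$ is the universal ring for the deformations with constant cohomology of some rational homotopy type. Taking instead $Y$ to be a point we get:

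\begin{corollary}\label{groups}
For every linear algebraic group $G_0$ over $\Q$ there is a simply connected finite complex $X$, as highly connected as desired, such that the algebraic group of homotopy classes of self equivalences of $X_\Q$ is isomorphic to $G_0$. \qed
\end{corollary}

Recall that $A$ is \emph{intrinsically formal} if every simply connected rational space with cohomology $A$ is formal.

\begin{corollary}\label{decision}
An algorithm deciding whether a cohomology algebra is intrinsically formal would give an algorithm deciding whether a polynomial with rational coefficients has a rational zero.
\end{corollary}

\begin{proof}
By a theorem of R. Robinson, see \cite[Remark 1.2(c)]{po}, the second problem reduces to deciding whether a projective hypersurface $Y$ has a rational point. The algebra $A$ given by Corollary \ref{projective} for $G_0=1$ is intrinsically formal if and only if $Y(\Q)$ is empty.

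Moreover, $A$ can be computed from $Y$. The ideals in Proposition \ref{cone} and \S\ref{automorphisms} are obtained by elimination. The parameters $r$, $h$ and $J$ can be found by search, because for each choice the conclusions of Proposition \ref{comparison}, of (\ref{height}), and of Propositions \ref{group} and \ref{range} are decidable.
\end{proof}

According to the preprint \cite{op}, no algorithm of the second kind exists. Granting that result, which is not used elsewhere in this paper, intrinsic formality is undecidable.

\begin{example}
If $Y$ is an elliptic curve and $G_0=1$, the non formal rational homotopy types with cohomology $A$ are indexed by the Mordell-Weil group of $Y$. There are finitely many of them exactly when the rank is zero.

If $Y=\operatorname{Spec}\Q[t]/(t^k)$, there is a single non formal type. It has a nontrivial first order deformation, which extends modulo $t^k$ and no further.
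\end{example}

\section{Closed manifolds and fibrations}\label{manifolds}

Imposing Poincar\'e duality does not restrict the moduli spaces.

\begin{theorem}\label{closed}
For every conical pair $(H,Z)$ there is an evenly graded Poincar\'e duality algebra, with augmentation ideal $P$, such that
$$\M_P\simeq Z\git(H\times\Gm).$$
The factor $\Gm$ acts trivially on $Z$ and records the action on the top class. Every simply connected rational space with reduced cohomology $P$ is the rationalization of a closed smooth manifold.
\end{theorem}

\begin{proof}
Let $A$ be the algebra built in \S\ref{automorphisms} from the dgl of Proposition \ref{cone}. Let $M$ be the $A_+$-module $(A_+)^\sharp$, graded so that the dual of a basis element $e$ has degree $12K\tau-\deg e$. Put $P=A\oplus M$ with $M^2=0$. Then $P_+$ satisfies Poincar\'e duality in dimension $12K\tau$.

The degrees of $A$ are at most $4K\tau$ and those of $M$ are at least $8K\tau$, so automorphisms preserve both summands. The $A_+$-linear endomorphisms of $M$ are the multiplications by elements of $A_+$. Hence $\aut(P)=G\times\Gm$, where $G$ fixes the top class and $\Gm$ scales $M$.

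Let $\D^0\subset\D_P$ be the sub dgl of derivations which preserve the number of letters of $M$. The factor $\Gm$ acts trivially on it. Consider an elementary derivation $v\mapsto x$ in $\D_P$ of degree $\le1$. As in Proposition \ref{range}, its length and its weight $w$ are bounded. For degree reasons, $x$ cannot contain more letters of $M$ than $v$ does. If it contains fewer, then $v$ has degree $12K\tau-\deg e$ and $x$ is a word of $L_A$. Thus $\deg x+\deg e\equiv w\pmod\tau$, which Lemma \ref{digits} excludes for large $J$. So $\D^0$ and $\D_P$ coincide in degrees $\le1$.

Restriction to $L_A$ is an equivariant surjection $\D^0\to\D_A$. Its kernel is the part of positive weight of the bar complex $\bigoplus_i\Hom(A^{\otimes i}\otimes M,M)$, which computes $\Ext_{A_+}(M,M)$. The module $M$ is injective, and its $A_+$-linear endomorphisms do not lower degrees, so they have weight $\le0$. The kernel is therefore acyclic. Proposition \ref{invariance} and Theorem \ref{quotients} now give the equivalence.

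Finally, the formal dimension is a multiple of $4$ and the middle cohomology is zero. So the signature and intersection form conditions of the Sullivan-Barge realization theorem \cite{ba}, \cite[Theorem 13.2]{su} hold with zero Pontryagin classes, as do the integrality conditions. That theorem provides the manifold.
\end{proof}

We end with fibrations. The set $[X,B\aut_1(F)]$ classifies the fibrations over a simply connected complex $X$ together with an identification of the fibre with $F$. It is the quotient by a unipotent group considered in \cite[\S9]{ss}.

\begin{theorem}\label{fibrations}
For every conical pair $(G\ltimes U,Z)$ there are an integer $k$ and a formal, simply connected rational space $F$ with finite dimensional cohomology such that
$$[\mathbb HP^k,B\aut_1(F)]\cong Z(\Q)/U(\Q).$$
\end{theorem}

\begin{proof}
Let $\g$ be the dgl of Proposition \ref{cone}, and let $k\ge1$ bound its weights. Let $\g^\flat$ be obtained from $\g$ by raising the degree of the elements of weight $w$ by $4w$. It is concentrated in degrees $\ge2$, so it is a Quillen model of a simply connected rational space $\langle\g^\flat\rangle$.

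Apply Theorem \ref{main} to $\g^\flat$, the group $\Gm$, and some $n>4k$. Let $F$ be the formal space with cohomology $A$. The derivations of $L_A$ of degree $\ge2$, together with the cycles of degree $1$, form a Quillen model of the classifying space $B\aut_1^*(F)$ of the identity component of the pointed self equivalences \cite{ss,ta}. Theorem \ref{main}(ii) therefore gives maps
$$\langle\g^\flat\rangle\longrightarrow B\aut_1^*(F)\longrightarrow B\aut_1(F),$$
of which the first is an isomorphism on $\pi_i$ for $i\le n$. So is the second, because its fibre $F$ is $n$-connected. Hence
$$[\mathbb HP^k,B\aut_1(F)]\cong[\mathbb HP^k,\langle\g^\flat\rangle]\cong\wmc\bigl(\Q[t]/(t^{k+1})\otimes\g^\flat\bigr),$$
where $t$ has homological degree $-4$. The second bijection is the standard model for mapping spaces \cite{be}.

If $x\in\g$ has degree $j\in\{0,-1,-2\}$ and weight $w$, then $t^i\otimes x$ has degree $j+4(w-i)$. This lies in $\{0,-1,-2\}$ only for $i=w$. So in these three degrees the last dgl is $\g$, and its set of gauge classes is $Z(\Q)/U(\Q)$.
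\end{proof}

\begin{thebibliography}{99}

\bibitem{an} D. Anick, \emph{Diophantine equations, Hilbert series, and undecidable spaces}, Ann. of Math. 122 (1985), 87--112.

\bibitem{al} M. Arkowitz and G. Lupton, \emph{Rational obstruction theory and rational homotopy sets}, Math. Z. 235 (2000), 525--539.

\bibitem{ba} J. Barge, \emph{Structures diff\'erentiables sur les types d'homotopie rationnelle simplement connexes}, Ann. Sci. \'Ecole Norm. Sup. 9 (1976), 469--501.

\bibitem{be} A. Berglund, \emph{Rational homotopy theory of mapping spaces via Lie theory for $L_\infty$-algebras}, Homology Homotopy Appl. 17 (2015), 343--369.

\bibitem{cv1} C. Costoya and A. Viruel, \emph{Every finite group is the group of self-homotopy equivalences of an elliptic space}, Acta Math. 213 (2014), 49--62.

\bibitem{cv2} C. Costoya and A. Viruel, \emph{On the realizability of group actions}, Adv. Math. 336 (2018), 299--315.

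\bibitem{dr} V. Dolgushev and C. Rogers, \emph{A version of the Goldman-Millson theorem for filtered $L_\infty$-algebras}, J. Algebra 430 (2015), 260--302.

\bibitem{fe} Y. F\'elix, \emph{D\'enombrement des types de $k$-homotopie. Th\'eorie de la d\'eformation}, M\'em. Soc. Math. France 3 (1980).

\bibitem{ffm} Y. F\'elix, M. Fuentes and A. Murillo, \emph{Realization of Lie algebras of derivations and moduli spaces of some rational homotopy types}, Algebr. Geom. Topol. 24 (2024), 2285--2305.

\bibitem{gp} N. Gordeev and V. Popov, \emph{Automorphism groups of finite dimensional simple algebras}, Ann. of Math. 158 (2003), 1041--1065.

\bibitem{hs} S. Halperin and J. Stasheff, \emph{Obstructions to homotopy equivalences}, Adv. Math. 32 (1979), 233--279.

\bibitem{ls} J.-M. Lemaire and F. Sigrist, \emph{D\'enombrement des types d'homotopie rationnelle}, C. R. Acad. Sci. Paris 287 (1978), 109--112.

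\bibitem{lu} G. Lupton, \emph{Algebras realized by $n$ rational homotopy types}, Proc. Amer. Math. Soc. 113 (1991), 1179--1184.

\bibitem{op} OpenAI, \emph{Hilbert's tenth problem over the rational numbers}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{po} B. Poonen, \emph{Existence of rational points on smooth projective varieties}, J. Eur. Math. Soc. 11 (2009), 529--543.

\bibitem{qu1} D. Quillen, \emph{Rational homotopy theory}, Ann. of Math. 90 (1969), 205--295.

\bibitem{qu2} D. Quillen, \emph{On the (co-)homology of commutative rings}, Proc. Sympos. Pure Math. 17 (1970), 65--87.

\bibitem{ss} M. Schlessinger and J. Stasheff, \emph{Deformation theory and rational homotopy type}, arXiv:1211.1647.

\bibitem{sy} H. Shiga and T. Yamaguchi, \emph{The set of rational homotopy types with given cohomology algebra}, Homology Homotopy Appl. 5 (2003), 423--436.

\bibitem{su} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. IH\'ES 47 (1977), 269--331.

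\bibitem{ta} D. Tanr\'e, \emph{Homotopie rationnelle: mod\`eles de Chen, Quillen, Sullivan}, Lecture Notes in Math. 1025, Springer, 1983.

\bibitem{va} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.

\bibitem{wi} C. Wilkerson, \emph{Applications of minimal simplicial groups}, Topology 15 (1976), 111--130.

\end{thebibliography}

\end{document}
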